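\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\LL{\mathbb{L}}
\def\z{\mathbf{z}}
\def\w{\mathbf{w}}
\def\e{\mathbf{e}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\fI{\mathfrak{I}}
\def\Frob{\mathrm{Frob}}
\def\Str{\mathrm{Str}}
\def\Exp{\mathrm{Exp}}
\def\Ext{\mathrm{Ext}}
\def\sgn{\mathrm{sgn}}
\def\cut{\mathrm{cut}}
\def\defn#1{{\em #1}}

\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Delta operators as Jordan types]{Parking functions, labelled polyominoes,\\ and Delta operators as Jordan types}
\author{Claude}
\date{Autonomous unpublished manuscript}

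\begin{abstract}
The cuts of a connected graph define a graded algebra, in a single set of variables, whose dimension is the number of spanning trees. For complete graphs it is counted by parking functions, and for complete bipartite graphs by doubly labelled parallelogram polyominoes, with the degree recording the area. We prove that the second parameter of Macdonald theory is also present in this algebra. It is given by the Jordan blocks of multiplication by the sum of the variables. Weighting each block by a Schur polynomial in $q$ and $t$, we obtain the Frobenius characteristic $\nabla(e_n)$ of diagonal harmonics in the first case, and $\Delta_{h_k}(e_n)$ in the second. More generally we obtain every $\Delta_{s_\lambda}\nabla^m(e_n)$. The same construction gives a symmetric $q,t$-analog of the number of spanning trees of any graph.
\end{abstract}

\maketitle
{\setcounter{tocdepth}{1}\footnotesize\tableofcontents}
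\parskip=6pt

\section{Introduction}
Parking functions and labelled parallelogram polyominoes are both enumerated by symmetric functions with two parameters $q$ and $t$, namely $\nabla(e_n)$ and $\Delta_{h_k}(e_n)$ (see \cite{ABG,BHMPS,GH}). The parameter $q$ counts area. The algebraic meaning of $t$ is known for $\nabla(e_n)$ by Haiman's theorem \cite{haiman}, where it is the degree of a diagonal harmonic polynomial in a second set of variables. Aval, Bergeron and Garsia \cite{ABG} noticed that their polyominoes are tied to the sandpile model on complete bipartite graphs, just as parking functions are tied to complete graphs. Their main question asks for a natural setting in which $\Delta_{h_k}(e_n)$ is the characteristic of a bigraded module, and which accounts for this parallel.

We show that the graph itself provides such a setting, and that no second set of variables is needed. Every connected graph $G$ has a classical graded algebra $Z_G$ that enumerates its parking functions by area. We decompose $Z_G$ into Jordan blocks for multiplication by one linear form, and give the weight $s_{(a,b)}(q,t)$ to a block that runs from area $a$ down to area $b$. Up to a sign twist, the result is $\nabla(e_n)$ for the complete graph. For complete bipartite graphs, it is $\Delta_{h_k}(e_n)$ on the part of the algebra indexed by labelled polyominoes. Both facts are cases of a single formula, stated in Section~\ref{sec:formula}, which covers all the functions $\Delta_{s_\lambda}\nabla^m(e_n)$. Thus these functions are determined by the ranks of the powers of one explicit nilpotent operator.

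The algebras $Z_G$ have been studied from many sides (see \cite{HS,HR,PS}), and so have their graded characters (see \cite{BR,RRT,woodruff}). These characters involve only one parameter. As for multiplication by a linear form, the results that we know of are the injectivity theorems of Hausel and Sturmfels \cite{HS} and of Swartz \cite{swartz}, which concern the lower half of the degrees. Our formula gives the whole Jordan type for the graphs considered. Second statistics on sandpile configurations appear in \cite{DS,DLB}. The closest precedent in spirit is the theory of affine Springer fibers, where a second grading arises from a filtration on (co)homology (see \cite{CO,OY}).

The proof occupies Sections~\ref{sec:modules} and~\ref{sec:derham}. It computes the cohomology of a twisted de Rham complex in two ways. One computation gives the dual of $Z_G$, and the other gives a deformation of a $GL_2$-module with the required character.

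\section{Cut algebras and labelled polyominoes}\label{sec:cuts}
Let $G$ be a connected graph, with multiple edges allowed but no loops, and let
$$g:=\#\{\text{edges}\}-\#\{\text{vertices}\}+1.$$
We take a variable $x_u$ for each vertex $u$, and write $\cP_G$ for the $\C$-algebra generated by the differences $x_u-x_{u'}$. To a nonempty proper set $U$ of vertices we attach the polynomial
$$\cut_U:=\prod_{\substack{\text{edges } uu'\\ u\in U,\ u'\notin U}}(x_u-x_{u'}).$$
The \defn{cut algebra} $Z_G$ is the quotient of $\cP_G$ by the ideal generated by all the $\cut_U$. It is one of the central zonotopal algebras of \cite{HR}, and it is the cohomology ring of the toric hyperk\"ahler quiver variety of $G$ (see \cite{HS}).

Fix a vertex $o$, called the \defn{root}. A \defn{$G$-parking function} assigns an integer $f(u)\geq0$ to each vertex $u\neq o$, subject to the following condition. Every nonempty set $U$ of such vertices must contain some $u$ for which $f(u)$ is less than the number of edges from $u$ to the complement of $U$. We call $g-\sum_u f(u)$ the \defn{area} of $f$.

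The products of edge differences, over the sets of edges whose removal leaves $G$ connected, span a space that maps isomorphically onto $Z_G$ (see \cite{HR}). The dual of this space has a basis of monomials whose exponents are the $G$-parking functions (see \cite{PS}). Hence, for the automorphisms of $G$ that fix $o$, the component of degree $g-a$ in $Z_G$ is the permutation module on the $G$-parking functions of area $a$. We therefore say that this component has \defn{area} $a$. Its dimension is the coefficient of $q^a$ in the Tutte polynomial $T_G(1,q)$.

\subsection*{A family of graphs}
For $k,n\geq1$ and $m\geq0$, let $G_{k,n}^{(m)}$ be the graph with $n$ \defn{inner} vertices $1,\ldots,n$ and $k$ \defn{outer} vertices $v_1,\ldots,v_k$. Two inner vertices are joined by $m$ edges, an inner and an outer vertex by one edge, and two outer vertices are not joined. The root is $v_1$, so that the group $\S_{k-1}\times\S_n$ acts.

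The graph $G_{1,n}^{(1)}$ is the complete graph $K_{n+1}$, and it gives the classical parking functions. The graph $G_{k,n}^{(0)}$ is the complete bipartite graph $K_{k,n}$. Its parking functions correspond to the set $\LL_{k,n}^{(2,\star)}$ of doubly labelled parallelogram polyominoes of \cite{ABG}. These have width $k$ and height $n$. The north steps of the upper path are labelled by the inner vertices, and the east steps of the lower path by the outer vertices, starting with $v_1$. Labels increase along consecutive steps. One sends an inner vertex to the abscissa of its step, and an outer vertex to the height of its step. This is the bijection of Dukes and Le Borgne \cite{DLB}, written for parking functions rather than recurrent configurations, and it preserves area.

Taking $\S_{k-1}$-invariants forgets the labels of the lower path. Thus the algebra
\begin{equation}\label{poly_algebra}
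 Z_{k,n}:=\big(Z_{K_{k,n}}\big)^{\S_{k-1}}
\end{equation}
is, as an $\S_n$-module graded by area, the module $\LL_{k,n}$ of labelled parallelogram polyominoes.

\section{Strings and the second grading}\label{sec:strings}
Consider a linear form $\xi=\sum_u\gamma_u x_u$ in $\cP_G$, so that $\sum_u\gamma_u=0$. We say that $\xi$ is \defn{admissible} if $\sum_{u\in U}\gamma_u\neq0$ for every nonempty proper set $U$ of vertices. The main example is
$$\xi_o:=\sum_{u\neq o}(x_u-x_o),$$
which is the sum of the variables once we set $x_o=0$.

Multiplication by $\xi$ is a nilpotent operator of degree one on $Z_G$, so it has a homogeneous Jordan basis. A \defn{string of type} $(a,b)$ is a Jordan block
$$f,\ \xi f,\ \ldots,\ \xi^{a-b}f,\qquad\text{with}\qquad \xi^{a-b+1}f=0,$$
in which $f$ has area $a$, and hence the last element has area $b$. Let $\Gamma$ be a group of automorphisms of $G$ that fixes $\xi$. Then $Z_G$ is a direct sum, over $a\geq b\geq0$, of a string of type $(a,b)$ tensored with a $\Gamma$-module $\cS_{a,b}$. If $\rho_{a,b}$ is the character of the image of the area $a$ component under $\xi^{a-b}$, then the character of $\cS_{a,b}$ is
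$$\rho_{a,b}-\rho_{a+1,b}-\rho_{a,b-1}+\rho_{a+1,b-1}.$$
We define the \defn{string characteristic} to be
\begin{equation}
 \Str(Z_G,\xi):=\sum_{a\geq b\geq 0}s_{(a,b)}(q,t)\ \mathrm{ch}(\cS_{a,b}),
\end{equation}
where $s_{(a,b)}(q,t)=q^at^b+q^{a-1}t^{b+1}+\cdots+q^bt^a$. For $\Gamma=\S_{k-1}\times\S_n$, we write characters as Frobenius characteristics, with the alphabet $\w$ for the first factor and $\z$ for the second.

This is the character of a canonical bigraded module. Indeed, the subspaces
$$\sum_{i-j=p}\ker(\xi^{i+1})\cap\mathrm{im}(\xi^j),\qquad p\in\mathbb{Z},$$
form the usual weight filtration of a nilpotent operator. In a string of type $(a,b)$, the element $\xi^jf$ has area $a-j$ and weight $a-b-2j$. On the associated graded space, take the area as $q$-degree, and the area minus the weight as $t$-degree. Then $\xi^jf$ contributes $q^{a-j}t^{b+j}$.

\begin{remark}
Take $\Gamma$ trivial and $\xi$ generic. Then $\Str(Z_G,\xi)$ is an invariant of the graph. It is symmetric and Schur positive in $q$ and $t$, and it specializes to $T_G(1,q)$ at $t=1$.
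\end{remark}

\section{Formula for the string characteristic}\label{sec:formula}
We write $H_\mu$ for the modified Macdonald polynomials, and use plethystic notation, with $\Exp[X]:=\sum_{d\geq 0}h_d[X]$. Set $M:=(1-q)(1-t)$. Let $B_\mu$ and $T_\mu$ be the sum and the product of the monomials $q^it^j$ over the cells $(i,j)$ of $\mu$. Let $\Pi_\mu$ be the product of the $1-q^it^j$ over the cells other than $(0,0)$. The operators $\Delta_f$ and $\nabla$ multiply $H_\mu$ by $f[B_\mu]$ and by $T_\mu$ respectively.

We need three classical identities (see \cite{GH,GHT}). With $\varpi_\mu$ denoting the usual product $\prod(q^{a}-t^{l+1})(t^{l}-q^{a+1})$ over the arms and legs of $\mu$, they are
\begin{align}
 e_n\!\left[\frac{XY}{M}\right]&=\sum_{\mu\vdash n}\frac{H_\mu[X]\,H_\mu[Y]}{\varpi_\mu},\label{cauchy}\\
 e_n[X]&=\sum_{\mu\vdash n}\frac{M B_\mu\Pi_\mu\,H_\mu[X]}{\varpi_\mu}\qquad(n\geq 1),\label{expand_e}\\
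 \Exp\!\left[\frac{X}{M}-XB_\mu\right]&=\widehat\nabla\left(\Exp\!\left[-\frac XM\right]H_\mu[1+X]\right).\label{tesler}
\end{align}
In the last one, which is Tesler's identity, $\widehat\nabla$ acts as $(-1)^d\,\nabla$ in degree $d$. Our main result is the following.

\begin{theorem}
For all $k,n\geq1$ and $m\geq0$, the graph $G=G_{k,n}^{(m)}$ satisfies
\begin{equation}\label{main}
 \Str(Z_G,\xi_o)=\sum_{\lambda\vdash k-1}s_\lambda(\w)\ \omega\,\Delta_{s_\lambda}\nabla^m(e_n(\z)).
\end{equation}
More generally, let $\xi$ be any admissible form, and $\Gamma$ any subgroup of $\S_{k-1}\times\S_n$ that fixes $\xi$. Then $\Str(Z_G,\xi)$ is the restriction to $\Gamma$ of the right hand side of \eqref{main}.
\end{theorem}

For $k=m=1$, and for the coefficient of $h_{k-1}(\w)$ when $m=0$, this reads
\begin{align}
 \Str(Z_{K_{n+1}},\xi_o)&=\omega\,\nabla(e_n(\z)),\label{complete}\\
 \Str(Z_{k,n},\xi_o)&=\omega\,\Delta_{h_{k-1}}(e_n(\z)).\label{bipartite}
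\end{align}
By Section~\ref{sec:strings}, Formula~\eqref{bipartite} describes a canonical bigraded $\S_n$-module attached to the polyomino algebra \eqref{poly_algebra}. By \eqref{complete}, the same construction for the complete graph gives the diagonal harmonics, up to sign twist. This is our answer to the question of \cite{ABG}. Setting $t=1$ in \eqref{bipartite} recovers D'Adderio's formula for the area enumeration of labelled polyominoes, stated in \cite{ABG}.

Here are some small values of \eqref{main}, in which $s_a$ and $s_{11}$ without an argument are evaluated at $(q,t)$:
\begin{align*}
 K_{2,2}:\quad& s_1(\w)\,\big((1+s_1)\,s_2(\z)+s_{11}(\z)\big),\\
 K_{3,2}:\quad& s_2(\w)\,\big((1+s_1+s_2)\,s_2(\z)+(1+s_1)\,s_{11}(\z)\big)\\
   &\qquad+s_{11}(\w)\,\big(s_1\,s_2(\z)+s_{11}(\z)\big),\\
 K_4:\quad& (s_3+s_{11})\,s_3(\z)+(s_1+s_2)\,s_{21}(\z)+s_{111}(\z).
\end{align*}

\begin{remark}
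The dimensions of the graded components do not determine the strings. For $K_4$ these dimensions are $1,3,6,6$, and the term $s_{11}=qt$ says that multiplication by $\xi$ from degree $2$ to degree $3$ is never bijective. This can be checked by hand. The six edges define the sides of a complete quadrangle in the projective plane. By Desargues' involution theorem, they meet a generic line $\xi=0$ in points $\pm a,\pm b,\pm c$, for a suitable coordinate $z$. The four cubic cuts restrict to the polynomials obtained from $(z-a)(z-b)(z-c)$ by an even number of sign changes of $a,b,c$. These share their leading and constant coefficients, so they are linearly dependent. Hence some combination of the cubic cuts is $\xi$ times a nonzero quadric.
\end{remark}

\begin{remark}
The dual of $Z_{K_{n+1}}$ is the space of polynomials $f(x_1,\ldots,x_n)$ such that
$$\prod_{i\in U}\Big(\partial_i\prod_{j\notin U}(\partial_i-\partial_j)\Big)f=0\qquad\text{for all nonempty } U\subseteq\{1,\ldots,n\}.$$
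Equip it with the operator $\partial_1+\cdots+\partial_n$, and twist it by the sign character. By \eqref{complete} and Haiman's theorem, the result is isomorphic to the $\S_n$-module of diagonal harmonics, graded by $x$-degree and equipped with the polarization operator $\sum_i x_i\partial_{y_i}$.
\end{remark}

\begin{remark}
Formula~\eqref{main} implies the Schur positivity of $\Delta_{s_\lambda}(e_n)$, conjectured in \cite{BGHT}. This consequence needs only Propositions~\ref{prop_M} and~\ref{prop_R} below, and does not involve the cut algebra.
\end{remark}

\section{Modules defined by vanishing along diagonals}\label{sec:modules}
For a finite set $X$, let $A_X:=\C[x_u,y_u\,:\,u\in X]$. It is bigraded, with $q$ and $t$ recording the degrees in $x$ and $y$. We write $P_u:=(x_u,y_u)$, and $\C[y_X]$ for the subalgebra generated by the $y_u$. Put $[n]:=\{1,\ldots,n\}$ and $A:=A_{[n]}$. Let $I_{ij}$ be the ideal $(x_i-x_j,\,y_i-y_j)$, with the convention that $I_{ij}^{-1}=I_{ij}^0=A$.

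Let $\e_1,\ldots,\e_n$ be the standard basis of $\C^n$, and let $\kappa_{ij}\in\mathfrak{gl}_n$ be the orthogonal projection onto the line spanned by $\e_i-\e_j$. As an element of the Lie algebra, $\kappa_{ij}$ acts on any polynomial representation $W$ of $GL_n$. It is diagonalizable, with integer eigenvalues $c\geq0$ and eigenspaces $W^{ij}_c$. We define
\begin{equation}\label{def_M}
 \cM(W):=\bigcap_{i<j}\ \bigoplus_{c\geq0}I_{ij}^{\,c-1}\otimes W_c^{ij}\ \subseteq\ A\otimes W,
\end{equation}
with $\S_n$ acting on both factors.

\begin{proposition}\label{prop_M}
If $W$ has character $f$, then $\cM(W)$ is a free $\C[y_1,\ldots,y_n]$-module, and
$$\Frob(\cM(W))=\omega\,\Delta_f\big(e_n[\z/M]\big).$$
\end{proposition}

Definition \eqref{def_M} is suggested by the dual Procesi bundle on the Hilbert scheme, and the formula is the one predicted by Haiman's vanishing conjecture for that bundle (see \cite{haiman}). We do not use this interpretation. Our proof relies on the two following results.

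The first was conjectured by Carlsson and Mellit \cite[Conj.~3.7]{CM}, and proved by Boixeda Alvarez and Losev \cite{BAL}. Let $C$ and $C'$ be disjoint sets of size $d$. Let $N$ be the quotient of $A_{C\sqcup C'}$ by the ideal of the union of the subspaces $\{P_i=P_{\psi(i)}\text{ for all }i\in C'\}$, as $\psi$ runs over the bijections $C'\to C$. Then $N$ is a free $\C[y_C]$-module, and its Frobenius characteristic for $\S_C\times\S_{C'}$ is
\begin{equation}\label{BAL}
 \sum_{\mu\vdash d}\frac{T_\mu\,H_\mu(\w)\,H_\mu(\z)}{\varpi_\mu}.
\end{equation}

The second is the \defn{acyclicity lemma} of Peskine and Szpiro \cite{PSz}. Let $0\to F_d\to\cdots\to F_0$ be a complex of finitely generated modules over a Noetherian local ring, with $\mathrm{depth}(F_p)\geq p$. If its homology in positive degrees has finite length, then that homology is zero.

\subsection*{Tensor powers}
Let $L$ be a finite set, and take $W=(\C^n)^{\otimes L}$. An element of $A\otimes W$ is then a function $\phi\mapsto f_\phi\in A$ on the set of maps $\phi:L\to[n]$. We write $\varepsilon_{v,i}$ for the indicator function of $\phi(v)=i$. As in Haiman's polygraphs, we let $A_L$ act by substituting $P_{\phi(v)}$ for $P_v$ in the component $\phi$. For each pair $i,j$ we have
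\begin{equation}\label{stable}
 x_v=(\text{an operator that commutes with }\kappa_{ij})+(x_i-x_j)\,\varepsilon_{v,i},
\end{equation}
and likewise for $y_v$. Multiplication by $\varepsilon_{v,i}$ acts on a single tensor factor, so it changes the eigenvalue of $\kappa_{ij}$ by at most one. Hence $\cM(W)$ is stable under $A_L$.

For subsets $C\subseteq L$ and $U\subseteq[n]$ of equal size, consider the minor
$$\varepsilon_{C,U}:=\det(\varepsilon_{v,i})_{v\in C,\,i\in U}.$$
It vanishes unless $\phi$ maps $C$ bijectively onto $U$. As a tensor, it is alternating in the factors indexed by $C$, and equal to $\e_1+\cdots+\e_n$ in the others. So it only involves the eigenvalues $0$ and $1$ of $\kappa_{ij}$, and it lies in $\cM(W)$.

Fix $U\subseteq[n]$. Form the module $\cM((\C^U)^{\otimes L})$, with $U$ in place of $[n]$, and let $Q_U$ be its submodule of functions supported on the surjections $L\to U$. For $C\subseteq L$, let $N_C$ be the quotient of $A_{L\sqcup U}$ by the ideal of the union of the subspaces
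$$\{P_i=P_{\psi(i)}\ \text{for all } i\in U\},\qquad \psi:U\to C\ \text{injective}.$$
Thus $N_C=0$ when $|C|<|U|$. Let $\e_C$ be the standard basis element of $\Lambda(\C^L)$ indexed by $C$. The restriction maps and the simplicial boundary make
$$\cN_p:=\bigoplus_{|C|=|U|+p}N_C\,\e_C,\qquad 0\leq p\leq|L|-|U|,$$
into a complex of $A_{L\sqcup U}$-modules. Sending $\e_C$ to $\varepsilon_{C,U}$ gives a well-defined map $\cN_0\to Q_U$. It kills the boundaries, because on maps $L\to U$ the columns of the matrix $(\varepsilon_{v,i})$ add up to a column of ones.

\begin{lemma}\label{lem_res}
The complex $\cN$ is a resolution of $Q_U$, and $Q_U$ is a free $\C[y_U]$-module.
\end{lemma}

\begin{proof}
We may assume that $|U|\leq|L|$. Suppose that $|C|=|U|+p$, and take $C'=U\sqcup U'$ with $|U'|=p$ in the definition of $N$. The $\S_{U'}$-invariants of $A_{U'}$ are generated by the polarized power sums. In $N$, each of these is the difference of the corresponding sums over $C$ and over $U$. Therefore
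\begin{equation}\label{NC}
 N_C\cong N^{\S_{U'}}\otimes A_{L\setminus C}.
\end{equation}
In each $x$-degree, $\cN$ is thus a complex of finitely generated free $\C[y_L]$-modules, of length $|L|-|U|$. Statements on depth below refer to a fixed $x$-degree.

{\em Exactness.} For a surjection $\phi:L\to U$, let $Y_\phi\subseteq\C^{L\sqcup U}$ be the subspace where $y_v=y_{\phi(v)}$ for all $v$. Localize over $\C[y_{L\sqcup U}]$ at a point $b$. Only the injections $\psi$ such that $b_{\psi(i)}=b_i$ for all $i$ survive. Suppose that $b$ lies on no $Y_\phi$. Then either no injection survives, and the complex is zero, or some $v\in L$ has $b_v\neq b_i$ for all $i\in U$. In the latter case no surviving injection takes the value $v$. All the maps $N_{C\cup\{v\}}\to N_C$ then become isomorphisms, and the complex is exact.

So the homology of $\cN$ is supported on the union of the $Y_\phi$. Its support over $\C[y_L]$ therefore has codimension at least $|L|-|U|$. The acyclicity lemma, applied at a minimal prime of the support of the homology in positive degrees, shows that this homology is zero. By the Auslander--Buchsbaum formula, $Q':=H_0(\cN)$ has depth at least $|U|$. It is finitely generated over $\C[y_U]$ in each $x$-degree, because of its support. Hence $Q'$ is free over $\C[y_U]$.

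{\em Injectivity of $Q'\to Q_U$.} Since $Q'$ is free, it is enough to localize at the generic point of each $Y_\phi$. The surviving injections are the sections of $\phi$. If two sections differ at a single place, and have images $C_1$ and $C_2$, then the boundary of $\e_{C_1\cup C_2}$ is $\pm\e_{C_1}\pm\e_{C_2}$. Thus the localization of $Q'$ is cyclic. Each $v$ is in the image of some section, so its generator is killed by all the $P_v-P_{\phi(v)}$. It is therefore a quotient of the localization of $A_U$. The component $\phi$ of $Q_U$ takes values in this same ring, and the generator is sent to $\pm1$ there. This gives injectivity.

{\em Surjectivity.} This is clear when $|U|\leq1$, so let $|U|\geq2$. As $Q'$ is free and $Q_U$ is torsion-free, it is enough to localize at a height one prime of $\C[y_U]$. Choose $i\neq j$ in $U$ so that all differences of the $y$'s, except possibly $\pm(y_i-y_j)$, become units. For $h\in U\setminus\{i,j\}$, the idempotent
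$$\varepsilon_{v,h}=\prod_{h'\in U\setminus\{h\}}\frac{y_v-y_{h'}}{y_h-y_{h'}}$$
then acts on both modules. So we may suppose that $f\in Q_U$ is supported on the maps that have prescribed nonempty fibers over all $h\neq i,j$.

Let $L'$ be the complement of these fibers. We regard $f$ as a function on $\{i,j\}^{L'}$, and write $\varepsilon_v:=\varepsilon_{v,i}$. The functions $1$ and $\varepsilon_v-\frac12$ are eigenvectors of $\kappa_{ij}$ in the factor $v$, with eigenvalues $0$ and $1$. Also, $f$ vanishes on the two constant maps. Hence
$$f=\sum_{\emptyset\neq C\subseteq L'}f_C\prod_{v\in C}\varepsilon_v,\qquad\text{with}\qquad f_C\in I_{ij}^{|C|-1}\quad\text{and}\quad\sum_Cf_C=0.$$
The minors show that $Q'$ contains $\varepsilon_v-\varepsilon_{v'}$, for all $v,v'\in L'$. On these functions, $P_v-P_j$ acts as $(P_i-P_j)\,\varepsilon_v$. So $Q'$ also contains
$$I_{ij}^{\,a-1}\,\varepsilon_{u_1}\cdots\varepsilon_{u_{a-1}}(\varepsilon_{u_1}-\varepsilon_{u_a})
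 =I_{ij}^{\,a-1}\,\varepsilon_{u_1}\cdots\varepsilon_{u_{a-1}}(1-\varepsilon_{u_a}),$$
for $a\geq 2$ and distinct $u_1,\ldots,u_a\in L'$. Fix $u_0\in L'$. By telescoping, $f_C\prod_{v\in C}\varepsilon_v$ is congruent to $f_C\,\varepsilon_{u_0}$ modulo $Q'$. Summing over $C$, we find that $f\in Q'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_M}]
By Schur--Weyl duality it is enough to treat $W=(\C^n)^{\otimes L}$, keeping track of the action of $\S_L$ with the alphabet $\w$. Filter $\cM(W)$ by the submodules of functions that vanish on all $\phi$ whose image has fewer than $d$ elements. Restriction embeds the $d$-th quotient in
$$\bigoplus_{|U|=d}Q_U\otimes A_{[n]\setminus U}.$$
This embedding is onto. Indeed, $Q_U$ is generated by the minors $\varepsilon_{C,U}$ by Lemma~\ref{lem_res}. These lie in $\cM(W)$, and vanish unless the image of $\phi$ contains $U$. Freeness follows.

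We compute the character from the resolution $\cN$, using \eqref{BAL} and \eqref{NC}. Taking $\S_{U'}$-invariants, for all sizes of $U'$, replaces $\z$ by $1+\z$. The generator $\e_C$ carries the sign of $\S_C$, and the map to $Q_U$ introduces the sign of $\S_U$. Together with $(-1)^p=(-1)^{|C|}(-1)^{|U|}$, this replaces $\w$ by $-\w$ and $\z$ by $-\z$. The factors $A_{L\setminus C}$ and $A_{[n]\setminus U}$ contribute $\Exp[\w/M]$ and $\Exp[\z/M]$. Thus the sum of the $\Frob(\cM(W))$, over all $n$ and all sizes of $L$, is
\begin{equation}\label{total}
 \Exp\!\left[\frac{\z+\w}{M}\right]\ \sum_\mu\frac{T_\mu\,H_\mu[1-\z]\,H_\mu[-\w]}{\varpi_\mu}.
\end{equation}
Now multiply \eqref{tesler} by $\omega H_\mu(\z)/\varpi_\mu$, sum over $\mu$, and use \eqref{cauchy} twice. With $\widehat\nabla$ acting on $X$, we get
\begin{align*}
 \Exp\!\left[\frac XM\right]\sum_\mu\frac{\omega H_\mu(\z)}{\varpi_\mu}\,\Exp[-XB_\mu]
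 &=\Exp\!\left[\frac{\z}{M}\right]\widehat\nabla\,\Exp\!\left[-\frac{(1-\z)X}{M}\right]\\
 &=\Exp\!\left[\frac{\z}{M}\right]\sum_\mu\frac{T_\mu\,H_\mu[1-\z]\,H_\mu[X]}{\varpi_\mu}.
\end{align*}
At $X=-\w$, this says that \eqref{total} equals
$$\sum_\mu\frac{\omega H_\mu(\z)}{\varpi_\mu}\,\Exp[\w B_\mu]=\sum_{n,\lambda}s_\lambda(\w)\ \omega\,\Delta_{s_\lambda}\big(e_n[\z/M]\big),$$
as required.
\end{proof}

\section{A twisted de Rham complex}\label{sec:derham}
We now fix $G=G_{k,n}^{(m)}$, an admissible form $\xi$, and a group $\Gamma$ as in the Theorem. For $n=1$ the graph is a tree, $Z_G=\C$, and both sides of \eqref{main} are $h_{k-1}(\w)\,h_1(\z)$. So we assume that $r:=n-1$ is positive. From here on, $L$ is the set of outer vertices and $W:=(\C^n)^{\otimes L}$. We write $\sgn$ for the sign character of $\S_n$.

Take anticommuting variables $\theta_1,\ldots,\theta_n$, to be thought of as the differentials $dy_i$. Let $R\subset S\subset\Omega$ be the algebras generated by the $x_i-x_j$, then also by the $y_i-y_j$, and then also by the $\theta_i-\theta_j$. Let $\fI_{ij}$ be the ideal $(x_i-x_j,\,y_i-y_j,\,\theta_i-\theta_j)$ of $\Omega$. For a set partition $\pi$ of $[n]$, write $i\sim j$ when $i\neq j$ lie in the same block, and set
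\begin{equation}\label{def_J}
 \cJ_\pi:=\bigcap_{i\sim j}\ \bigoplus_{c\geq0}\fI_{ij}^{\,m+c}\otimes W_c^{ij}\ \subseteq\ \Omega\otimes W.
\end{equation}
When $\pi$ has a single block we simply write $\cJ$, and $\cJ^p$ denotes its part of degree $p$ in the $\theta$'s.

The derivations
$$d:=\sum_i\theta_i\,\partial_{y_i},\qquad \iota_x:=\sum_ix_i\,\partial_{\theta_i},\qquad \iota_y:=\sum_iy_i\,\partial_{\theta_i},\qquad E:=\sum_ix_i\,\partial_{y_i}$$
preserve each $\fI_{ij}$. They therefore act on each $\cJ_\pi$, through the factor $\Omega$, and so does the group $GL_2$ acting on the pairs $(x_i,y_i)$. We also let $\xi(x)$ be the operator that multiplies the component $\phi$ by
$$\sum_{i\in[n]}\gamma_i\,x_i+\sum_{v\in L}\gamma_v\,x_{\phi(v)},$$
and define $\xi(y)$ and $\xi(\theta)$ in the same way. The argument of \eqref{stable} shows that these three operators preserve each $\cJ_\pi$. We consider the two differentials
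$$\xi(\theta)\qquad\text{and}\qquad D:=d+\xi(\theta).$$
Both commute with $\Gamma$ and $E$, and both preserve the $x$-degree. The complex $(\cJ,\xi(\theta))$ is modelled on the complex of logarithmic forms of Solomon and Terao \cite{ST}, and on Haiman's Koszul resolution of the zero fiber of the Hilbert scheme \cite{haiman}.

\begin{lemma}\label{lem_exact}
If $\pi$ has at least two blocks, then $\cJ_\pi$ is exact for both differentials.
\end{lemma}

\begin{proof}
Let $\beta$ be a block, and set $\iota_\beta:=\sum_{i\in\beta}\partial_{\theta_i}$. This derivation kills the generators of $\fI_{ij}$ whenever $i\sim j$, so it preserves $\cJ_\pi$. Its anticommutator with $\xi(\theta)$ multiplies the component $\phi$ by the sum of the $\gamma_u$ over $u\in\beta\cup\phi^{-1}(\beta)$. This sum is nonzero, since $\xi$ is admissible. The anticommutator is thus an invertible operator on $W$. Its inverse is a polynomial in it, and so also preserves $\cJ_\pi$. For $D$, we must add the operator $\sum_{i\in\beta}\partial_{y_i}$, which is locally nilpotent and commutes with the previous one. In both cases an automorphism of the complex is homotopic to zero.
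\end{proof}

\subsection*{The bigraded module}
A point of $\mathrm{Spec}(S)$ is a configuration $(P_1,\ldots,P_n)$ in the plane, up to translation. When we localize at such a point, the conditions in \eqref{def_J} for which $P_i\neq P_j$ become empty.

\begin{proposition}\label{prop_R}
The cohomology of $(\cJ,\xi(\theta))$ is concentrated in degree $r$. It is a finite dimensional $GL_2\times\Gamma$-module $\cR$, and the character of $\cR\otimes\sgn^{m+1}$ is the restriction to $\Gamma$ of the right hand side of \eqref{main}.
\end{proposition}

\begin{proof}
Let $V\subset\C^n$ be the span of the $\e_i-\e_j$, so that $\Omega=S\otimes\Lambda V$. The Hodge star $\Lambda^{r-p}V\cong\Lambda^pV\otimes\sgn$ sends the multiples of $\theta_i-\theta_j$ to the kernel of $\kappa_{ij}$. It sends their orthogonal complement to the eigenspace of eigenvalue $1$. In $\fI_{ij}^{\,a}$, the coefficients of these two kinds of forms vanish on $P_i=P_j$ to order $a-1$ and $a$ respectively. Since $\kappa_{ij}$ acts by $1$ on the determinant representation, we get
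\begin{equation}\label{J_as_M}
 \cJ^{r-p}\otimes\C\big[{\textstyle\sum x_i,\sum y_i}\big]\ \cong\ \cM\big(\Lambda^pV\otimes{\det}^{m}\otimes W\big)\otimes\sgn^{m+1}.
\end{equation}
The splitting $\Lambda^p\C^n\cong\Lambda^pV\oplus\Lambda^{p-1}V$ respects $\S_n$ and all the $\kappa_{ij}$. So the right hand side of \eqref{J_as_M} makes sense, and Proposition~\ref{prop_M} applies to it, with $\Lambda^pV$ contributing the eigenvalue $e_p[B_\mu-1]$.

In particular $y_1-y_2,\ldots,y_{n-1}-y_n$ is a regular sequence on each $\cJ^p$, which therefore has depth at least $r$ over $S$. At any point other than the origin, $\cJ$ has the same localization as some $\cJ_\pi$ with at least two blocks. By Lemma~\ref{lem_exact}, the cohomology of $(\cJ,\xi(\theta))$ has finite length. By the acyclicity lemma, it is concentrated in degree $r$.

The character of $\cR$ is then the alternating sum of those of the $\cJ^{r-p}$. We have $\sum_{p=0}^r(-1)^pe_p[B_\mu-1]=\Pi_\mu$. As a $GL_n\times\S_{k-1}$-module, $W$ has character $e_1\sum_{\lambda\vdash k-1}s_\lambda\cdot s_\lambda(\w)$. Removing the polynomial ring in \eqref{J_as_M} multiplies characters by $M$. Altogether we obtain
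$$\sum_{\lambda\vdash k-1}s_\lambda(\w)\ \omega\sum_{\mu\vdash n}s_\lambda[B_\mu]\,T_\mu^m\ \frac{MB_\mu\Pi_\mu\,H_\mu(\z)}{\varpi_\mu},$$
and we conclude with \eqref{expand_e}.
\end{proof}

\subsection*{Deformation}
An irreducible $GL_2$-module of character $s_{(a,b)}(q,t)$ is a single Jordan block for $E$, which occupies the $x$-degrees $b,\ldots,a$. We now show that these blocks survive when $\xi(\theta)$ is deformed into $D$.

\begin{proposition}\label{prop_deform}
The cohomology of $(\cJ,D)$ is concentrated in degree $r$. Denoting it by $\cH$, there is an isomorphism of $\Gamma$-modules $\cH\cong\cR$ which preserves the $x$-degree, and which carries $\xi(x)$ to $-E$.
\end{proposition}

\begin{proof}
We have
$$D\,\iota_x+\iota_x\,D=E+\xi(x).$$
Hence $\xi(x)=-E$ on the cohomology of $D$, and it is enough to compare the actions of $E$.

Filter $\cJ$ by the total degree in $x$ and $y$. The operator $d$ lowers this degree, while $\xi(\theta)$ and $E$ preserve it. So the associated graded complex of $(\cJ,D)$ is $(\cJ,\xi(\theta))$. By Proposition~\ref{prop_R}, the cohomology of $D$ is concentrated in degree $r$. Moreover, $\cH$ has an increasing filtration $\cH_{\leq\ell}$, stable under $E$ and $\Gamma$, whose $\ell$-th quotient is the part of $\cR$ of total degree $\ell$. This quotient is a sum of Jordan blocks that occupy intervals $[b,a]$ with $a+b=\ell$.

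We show that the filtration splits, working in the multiplicity space of each irreducible representation of $\Gamma$. Suppose by induction that $\cH_{\leq\ell-1}$ is a sum of blocks $[b',a']$ with $a'+b'<\ell$. Take a block $[b,a]$ of the $\ell$-th quotient, and lift its first vector to an element $f\in\cH_{\leq\ell}$ of $x$-degree $b$. Then $E^{a-b+1}f$ lies in $\cH_{\leq\ell-1}$, and has degree $a+1$. Any block $[b',a']$ that contains $a+1$ has $b'<b$, so it also contains $b$. Hence $E^{a-b+1}f=E^{a-b+1}f'$, for some $f'\in\cH_{\leq\ell-1}$ of degree $b$. The element $f-f'$ generates a lift of the block. Doing this for all blocks gives the splitting.
\end{proof}

\subsection*{Back to the cut algebra}
It remains to compute $\cH$ in a way that eliminates the variables $y$ and $\theta$.

\begin{proposition}\label{prop_dual}
There is an isomorphism of $\Gamma$-modules $Z_G\cong\cH^*\otimes\sgn^{m+1}$. It matches area $a$ with $x$-degree $a$, and carries multiplication by $\xi$ to the transpose of $\xi(x)$.
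\end{proposition}

\begin{proof}
For a set $\sigma$ of two-block partitions of $[n]$, let $\pi(\sigma)$ be their common refinement. The inclusion maps, with the usual signs, define a \v{C}ech complex
$$\cC^j:=\bigoplus_{|\sigma|=j}\cJ_{\pi(\sigma)},\qquad\text{with}\qquad\cC^0=\cJ.$$
Together with $D$ it forms a bounded double complex. By Lemma~\ref{lem_exact}, the total cohomology is that of $(\cJ,D)$. All the maps used below commute with $\Gamma$ and $\xi(x)$.

The cohomology of the \v{C}ech differential alone is finite dimensional. Indeed, localize at a point of $\mathrm{Spec}(S)$ other than the origin, and choose a two-block partition that separates no pair with $P_i=P_j$. Adding this partition to $\sigma$ does not change the localization of $\cJ_{\pi(\sigma)}$. The localized complex is then the cone of an identity map, so it is exact.

Define the \defn{level} to be the total degree in $y$ and $\theta$. In each $x$-degree, let $\widehat\cC$ be the direct product of the level components of $\cC$. By the previous paragraph, the inclusion $\cC\to\widehat\cC$ is an isomorphism on \v{C}ech cohomology, hence on total cohomology. On $\widehat\cC$ the operator $\exp(\xi(y))$ is defined, it commutes with the \v{C}ech differential, and
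$$D=\exp(-\xi(y))\circ d\circ\exp(\xi(y)).$$
So we may replace $D$ by $d$. Now $d\,\iota_y+\iota_y\,d$ is multiplication by the level, so only level zero contributes. We conclude that $\cH$ is the only cohomology, in degree $r$, of the \v{C}ech complex $\cC_0$ built from the $R$-modules
$$J_\pi:=\bigcap_{i\sim j}\ \bigoplus_{c\geq0}(x_i-x_j)^{m+c}R\otimes W_c^{ij}.$$

These modules are easy to describe. For $\beta\subseteq[n]$, put $p_\beta(z):=\prod_{i\in\beta}(z-x_i)$. Let $\cB_\beta\subseteq R^\beta$ be the set of vectors $(f(x_i))_{i\in\beta}$, with $f\in R[z-x_1]$. It is isomorphic to $R[z-x_1]/(p_\beta)$, so it is a free $R$-module. Put $\cB_\pi:=\bigoplus_{\beta\in\pi}\cB_\beta$, and let $\delta_\pi$ be the product of the $x_i-x_j$ over $i<j$ with $i\sim j$. Then
\begin{equation}\label{J_free}
 J_\pi=\delta_\pi^m\ \cB_\pi^{\otimes L}.
\end{equation}
Indeed, each side is the intersection of its localizations at the height one primes of $R$. At the prime $(x_i-x_j)$, with $i\sim j$, the module $\cB_\pi$ becomes $\ker(\kappa_{ij})\oplus(x_i-x_j)\,\mathrm{im}(\kappa_{ij})$. At all the other primes it becomes the whole of $R^n$. This proves \eqref{J_free}.

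Thus $\cC_0$ is a complex of free $R$-modules, whose only cohomology is the finite length module $\cH$ in degree $r$. Writing $J^\vee$ for the $R$-dual of $J$, and omitting the index for the one-block partition, we get
\begin{equation}\label{ext}
 J^\vee\Big/\sum_{|\pi|=2}J_\pi^\vee\ \cong\ \Ext_R^r(\cH,R)\ \cong\ \cH^*\otimes\sgn.
\end{equation}
The second isomorphism is graded local duality. Under it, degree $-a-r$ corresponds to degree $a$ in $\cH$.

We compute the duals with the pairing $\sum_\phi f_\phi f'_\phi$, for which $\xi(x)$ is self-adjoint. By Lagrange interpolation, $\cB_\beta^\vee$ consists of the vectors $(f(x_i)/p_\beta'(x_i))_{i\in\beta}$. Let us multiply all the $J_\pi^\vee$ by the operator
$$\prod_{i<j}(x_i-x_j)^m\ \prod_{v\in L}p_{[n]}'(x_v),$$
where $x_v$ acts as $x_{\phi(v)}$ on the component $\phi$. This operator transforms by $\sgn^m$, and its degree is $m\binom n2+k(n-1)=g+r$. It turns $J^\vee$ into
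$$\cB_{[n]}^{\otimes L}=\cP_G\big/\big(p_{[n]}(x_v)\,:\,v\in L\big).$$
For $\pi=\{\beta,\beta'\}$ and $i\in\beta$, we have $p'_{[n]}(x_i)/p'_\beta(x_i)=p_{\beta'}(x_i)$, while $p_{\beta'}(x_j)=0$ for $j\in\beta'$. So $J_\pi^\vee$ is turned into the ideal generated by the products
$$\prod_{i\in\beta,\ j\in\beta'}(x_i-x_j)^m\ \prod_{v\in C}p_{\beta'}(x_v)\prod_{v\in L\setminus C}p_\beta(x_v)=\pm\,\cut_{\beta\cup C},\qquad C\subseteq L.$$
As $\pi$ varies, we obtain exactly the cuts of $G$ that separate some inner vertices. The other cuts generate the same ideal as the $\cut_{\{v\}}=p_{[n]}(x_v)$. Hence the left hand side of \eqref{ext} is turned into $Z_G$. Degree $-a-r$ is turned into degree $g-a$, that is, area $a$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Transposition turns a Jordan block occupying the degrees $[b,a]$ into a string of type $(a,b)$. By Propositions~\ref{prop_deform} and~\ref{prop_dual}, the module $\cS_{a,b}$ is therefore dual to the multiplicity space of $s_{(a,b)}(q,t)$ in $\cR\otimes\sgn^{m+1}$. By Proposition~\ref{prop_R}, the character of this space is the coefficient of $s_{(a,b)}(q,t)$ in the right hand side of \eqref{main}, restricted to $\Gamma$. This character is real, so it is unchanged by duality.
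\end{proof}

\section{Future considerations}
Our proof determines the Jordan type of $\xi_o$ without exhibiting a Jordan basis. It would be interesting to construct one that is indexed by parking functions or labelled polyominoes, and in which the $t$-degree is a known statistic such as dinv or bounce.

For graphs outside the family $G_{k,n}^{(m)}$, we do not know whether all admissible forms have the same Jordan type. Nor do we know a formula for the polynomial $\Str(Z_G,\xi)$. Complete multipartite graphs are the natural next case.

\end{document}
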